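\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\til}{\widetilde}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ba}{\mathbf a}
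\newcommand{\bT}{\mathbf T}

\begin{document}

\title[Non-cubulable surface-by-free groups]{Hyperbolic Surface-by-free Groups Need Not Be Cubulable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $g$ we construct an exact sequence
$$1\to H\to G\to Q\to 1$$
in which $H$ is the fundamental group of a closed surface of genus $g$, $Q$ is free of finite rank, $G$ is hyperbolic, and the pair $(G,H)$ has relative property (T). Such a group acts properly on no CAT(0) cube complex, has no quasiconvex codimension one subgroup, and does not virtually algebraically fiber. This answers three questions of Mj in the negative. In particular, Wise's quasiconvex hierarchy theorem fails without quasiconvexity, even for an amalgam along a surface group. The proof combines the subharmonicity of energy on Teichm\"uller space, an expansion of the conformal radius, volume-preserving flows over moduli space, and the geometry of Weil-Petersson random surfaces.
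\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider an exact sequence
\begin{equation}\label{ses}
1\to H\to G\to Q\to 1,
\end{equation}
where $H$ is the fundamental group of a closed orientable surface of genus at least two and $Q$ is free of finite rank. By work of Farb-Mosher \cite{FM} and Hamenst\"adt \cite{Ham}, $G$ is hyperbolic exactly when the monodromy embeds $Q$ as a convex cocompact subgroup of the mapping class group. Call a group \emph{cubulable} if it acts properly and cocompactly on a CAT(0) cube complex. For hyperbolic groups, the theorems of Agol \cite{Agol} and Wise \cite{Wise} make this equivalent to being virtually compact special, and to virtually having a quasiconvex hierarchy. Mj asked the following \cite[Questions 1.1(i), 1.5 and 1.4]{Mj}.

\begin{qn}\label{qn}
\hfill
\begin{enumerate}
\item Is every hyperbolic group $G$ as in \eqref{ses} cubulable?
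\item Does every such $G$ at least have a quasiconvex codimension one subgroup?
\item Suppose a hyperbolic group splits as a finite graph of hyperbolic groups whose vertex groups are virtually special. Is it virtually special, even if the edge groups are not quasiconvex?
\end{enumerate}
\end{qn}

We show that all three answers are negative.

\subsection{Motivation and context}
The evidence so far has pointed the other way. If $Q=\Z$, then $G$ is a closed hyperbolic 3-manifold group, and it is cubulable by Kahn-Markovic and Bergeron-Wise \cite{KM,BW}, or by Dufour \cite{Duf}. Hagen-Wise \cite{HW} cubulated hyperbolic free-by-cyclic groups, and Dahmani-Krishna-Mutanguha \cite{DKM} extended this to all hyperbolic fibers. For $Q$ of higher rank, Mj \cite{Mj} cubulated the groups that arise from tight trees of homologous curves with large links, using a reduction theorem proved with Manning and Sageev. With quasiconvex edge groups, part (3) is Wise's hierarchy theorem.

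The familiar sources of non-cubulable hyperbolic groups do not apply here. These are infinite Kazhdan subgroups \cite{NR} (see \cite{MR} for a recent instance), K\"ahler rigidity \cite{DP}, and, lately, the failure of residual finiteness \cite{OAI}. A group as in \eqref{ses} is residually finite and locally indicable, and each of its Kazhdan subgroups is trivial. The closest negative result known to us is due to Kropholler-Vidussi-Walsh \cite{KVW}. They obtain free-by-free groups that do not virtually algebraically fiber from property (T) for $\operatorname{Aut}(F_n)$. Their monodromy groups are very large, and their extensions are not hyperbolic. The difficulty in Question \ref{qn} is to obtain rigidity from a monodromy group that is free and convex cocompact.

\subsection{Statement of results}
A pair $(G,H)$ has \textbf{relative property (T)} if every unitary representation of $G$ with almost invariant vectors has a nonzero $H$-invariant vector.

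\begin{theorem}\label{main}
For every sufficiently large $g$ there is an exact sequence \eqref{ses}, with $H$ of genus $g$ and $G$ hyperbolic, such that $(G,H)$ has relative property (T).
\end{theorem}

\begin{cor}\label{cor-main}
Let $G$ be as in Theorem \ref{main}.
\begin{enumerate}
\item In every action of $G$ on a CAT(0) cube complex, $H$ has bounded orbits. The group $G$ is not cubulable, is not virtually special, and does not have the Haagerup property.
\item Every codimension one subgroup of $G$ contains a finite index subgroup of $H$. None is quasiconvex.
\item If $G'<G$ has finite index, every homomorphism $G'\to\Z$ vanishes on $G'\cap H$. The group $G$ does not virtually algebraically fiber.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor-amalgam}
There is a hyperbolic amalgam $G_1\ast_HG_2$, with $G_1,G_2$ hyperbolic and virtually special and $H$ a closed surface group, that is not virtually special.
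\end{cor}

We do not decide whether $G$ is linear \cite[Question 1.1(ii)]{Mj}, and we give no explicit bound on the genus or on the rank of $Q$.

\subsection{Scheme of the paper}
Here is the idea. Suppose the monodromy fixed a cohomology class of the fiber with unitary coefficients, and let $\alpha$ be the holomorphic 1-form that represents it. Deform the fiber inside many widely separated discs, holomorphically in a parameter $s$. Suppose that the discs are equidistributed, on average over the bundle, both before and after the deformation. Then the mean derivative of the energy vanishes, and subharmonicity of the energy forces $\alpha$ to be holomorphic in $s$. Equidistribution also shows that the mean of $|\alpha|^2$ at the centers of the discs is proportional to the inverse square of a conformal radius. For a suitable deformation this quantity is
$$1+4|s|^2-2|s|^4+\cdots,$$
which is not the squared norm of a holomorphic function with values in a Hilbert space.

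Section \ref{sec-model} sets up the deformation, defines \emph{equidistributed} bundles, and states the two theorems that together give Theorem \ref{main}. Section \ref{sec-T} proves that equidistribution implies relative property (T). The next four sections construct equidistributed bundles with hyperbolic fundamental group. In Section \ref{sec-flows} we realize the deformation, up to a small error, by flows that preserve a measure on moduli space. Section \ref{sec-stars} arranges equidistribution at every point of a surface. Section \ref{sec-flare} assembles a random tree of surfaces and proves that most of its paths flare. Section \ref{sec-proof} passes to a finite graph. The corollaries are deduced in Section \ref{sec-cons}.

Several ideas are borrowed. The negative coefficient above is a form of the non-unitarity of Virasoro representations at central charge zero \cite{Gomes}. The link between the Virasoro algebra and moduli space goes back to \cite{FS,BS}, among others. Lemma \ref{lem-hub} is a variant of the variational formulas of Forni \cite{Forni} and Toledo \cite{Tol}; Markovi\'c-To\v si\'c \cite{MT} applied such formulas to invariant classes on covers. Obtaining rigidity from a local averaging condition and hyperbolicity from randomness follows the pattern of \.Zuk's work \cite{Zuk}.

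\section{Graphs of surfaces and the local model}\label{sec-model}

\subsection{Surface bundles over graphs}
Surfaces are closed, oriented and hyperbolic. A \textbf{bundle} over a connected graph $\Gamma$ consists of a surface $S_z$ for each vertex $z$ and an orientation-preserving diffeomorphism for each edge. If $\Gamma$ is finite, the fundamental group $G$ of the total space fits into \eqref{ses} with $Q=\pi_1\Gamma$.

All paths in graphs are without backtracking. Along a path $z_{-n},\dots,z_n$, lifts of the edge maps identify the universal covers, so we obtain distance functions $d_{-n},\dots,d_n$ on a single plane. The path \textbf{$M$-flares} if there is a constant $C$ such that
$$\max(d_{-n},d_n)\ge M d_0-C$$
for all pairs of points. This depends only on the homotopy classes of the edge maps.

\begin{theorem}[Bestvina-Feighn \cite{BF}]\label{BF}
If $\Gamma$ is finite and, for some $n$, all paths of length $2n$ $2$-flare, then $G$ is hyperbolic.
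\end{theorem}

Indeed, the widths of a thin hallway of length $2n$ differ by a bounded amount from the distances $d_j$ of one pair of points, so the hallways flare condition holds.

\subsection{The local model}
Let $(\D,h_0)$ be the Poincar\'e disc and $U=\{|z|\le 1/2\}$. Fix a smooth function $\kappa$ that equals $0$ on $[0,1/4]$ and $1$ on $[1/2,\infty)$. For small $s\in\C$,
$$W_s(z)=z+\kappa(|z|)\,(sz^{-1}+s^2z^{-3})$$
is a diffeomorphism of $\C$. Its Beltrami coefficient $\mu_s$ is holomorphic in $s$ and is supported in $\{1/4\le|z|\le1/2\}$. Let $R_s:W_s(\D)\to\D$ be the Riemann map with $R_s(0)=0$ and $R_s'(0)>0$, and put
$$\Theta_s=R_s\circ W_s:\D\to\D .$$
The curve $W_s(\partial\D)$ is an analytic perturbation of the circle. Hence $R_s$ is holomorphic on a fixed neighborhood of $\overline\D$ and real-analytic in $s$, and $\Theta_s$ is a diffeomorphism of $\overline\D$ that is conformal near $0$ and near $\partial\D$. We have
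\begin{equation}\label{cov}
\Theta_{e^{2i\theta}s}(e^{i\theta}z)=e^{i\theta}\Theta_s(z),
\end{equation}
and likewise for $W_s$ and $R_s$. In particular these maps are odd.

\begin{lemma}\label{lem-radius}
$|\Theta_s'(0)|^2=1+4|s|^2-2|s|^4+O(|s|^6)$.
\end{lemma}

\begin{proof}
Write $\log(R_s(w)/w)=\sum_{k\ge0}c_kw^{2k}$. By \eqref{cov} and real-analyticity, $c_k=O(|s|^k)$. By \eqref{cov} we may also take $s$ real, and then each $c_k$ is real. Put $\zeta=z^2$ and $u=1+s\zeta^{-1}+s^2\zeta^{-2}$. The condition $|\Theta_s|=1$ on the circle reads
$$\operatorname{Re}\Big(\log u+\sum_k c_k\zeta^ku^{2k}\Big)=0\qquad(|\zeta|=1).$$
The Fourier coefficients of orders $0,1,2$ give
\begin{align*}
c_0+2sc_1+10s^2c_2&=O(s^6),\\
s+(1+3s^2)c_1+4sc_2&=O(s^5),\\
\tfrac12s^2+c_2&=O(s^4).
\end{align*}
So $c_1=-s+5s^3+O(s^5)$ and $c_0=2s^2-5s^4+O(s^6)$. Finally $|\Theta_s'(0)|^2=e^{2c_0}$.
\end{proof}

\begin{lemma}\label{lem-nonmob}
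If $s\ne s'$, the restriction of $\Theta_{s'}\Theta_s^{-1}$ to $\partial\D$ is not M\"obius.
\end{lemma}

\begin{proof}
The map $W_{s'}W_s^{-1}$ is conformal outside $W_s(\D)$. If the restriction were M\"obius, the boundary values of this map would also extend conformally to the inside. We would get an automorphism of $\C$ of the form $w+O(1/w)$, which is the identity. Then $s=s'$.
\end{proof}

Fix $\tau>0$ small and put $\Omega=\{|s|^2\le2\tau\}$. We need $\tau$ small here and in Proposition \ref{prop-flow}(1); both requirements are absolute. Let $B\subset\{|z|<1/4\}$ be a disc centered at $0$, and let $A(s)$ be the hyperbolic area of $\Theta_s(B)$. It depends only on $|s|$. As $B$ shrinks, $A(s)/A(0)\to|\Theta'_s(0)|^2$. So by Lemma \ref{lem-radius} we can fix $B$ such that
\begin{equation}\label{concave}
A(0)+A(\sqrt{2\tau})<2A(\sqrt\tau).
\end{equation}
Let $P_N\subset\Omega$ consist of $0$ and of $N$ equally spaced points on each of the circles $|s|^2=\tau$ and $|s|^2=2\tau$. From now on an unadorned $C$ denotes a constant that depends only on the local model, that is, on $\kappa$, $\tau$ and $B$.

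\subsection{Equidistributed bundles}
A \textbf{frame} on $S$ is a unit tangent vector $x$. It determines a locally isometric, orientation-preserving covering $\iota_x:\D\to S$ that takes the positive real direction at $0$ to $x$. We normalize the Liouville measure $\vol$ on $T^1S$ so that it projects to area. Let $X$ be a finite set of frames such that the maps $\iota_x|_U$, $x\in X$, are disjoint embeddings. Then $S(s)$ denotes the Riemann surface obtained by inserting $\mu_s$ in each of these copies of $U$.

\begin{defn}\label{def-equi}
A bundle over a finite connected bipartite graph is \textbf{$(N,\ep)$-equidistributed} if there are $\rho\in(0,1]$, an integer $q\geq 1$, and the following structure.

The two classes of vertices are non-empty and are called \textbf{hubs} and \textbf{junctions}. Each junction has a type in $P_N$ and has valence at most $q$. It is \textbf{full} if its valence is $q$. Each hub $b$ has, for each $s\in P_N$, exactly one edge to a junction of type $s$, and it carries a set of frames $X_b$ as above. If the edge $e$ joins $b$ to a junction $v$ of type $s$, the edge map $\phi_e:S_b(s)\to S_v$ is $2$-quasiconformal. Let $m_e:S_v\to[0,1)$ be the modulus of the Beltrami differential of $\phi_e^{-1}$. We require:
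\begin{enumerate}
\item[(E1)] For each such $e$ and each $x\in X_b$ there is a frame $x_e$ on $S_v$ with $\phi_e\circ\iota_x=\iota_{x_e}\circ\Theta_s$ on $U$.
\item[(E2)] The proportion of hubs that have a non-full neighbor is at most $\ep\rho$.
\item[(E3)] If $v$ is full, then $\sum_{e\ni v}m_e\le\ep\rho q$ at every point of $S_v$.
\item[(E4)] If $v$ is full, then $T^1S_v$ has a measurable partition into cells $\mathfrak c$ of diameter at most $\ep$, each of which contains between $(1-\ep)\rho q\vol(\mathfrak c)$ and $(1+\ep)\rho q\vol(\mathfrak c)$ of the frames $x_e$, counted over all edges $e\ni v$.
\end{enumerate}
\end{defn}

Thus the discs have density about $\rho$, and the failure of the edge maps to be conformal is, on average, much smaller than $\rho$.

\subsection{The two main steps}
Theorem \ref{main} is the conjunction of a reduction theorem and an existence theorem.

\begin{theorem}\label{thm-T}
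There are $N$ and $\ep>0$ such that, for every $(N,\ep)$-equidistributed bundle, $(G,H)$ has relative property (T).
\end{theorem}

\begin{theorem}\label{thm-exist}
Given $N$ and $\ep>0$, for every sufficiently large $g$ there is an $(N,\ep)$-equidistributed bundle of genus $g$ with hyperbolic fundamental group.
\end{theorem}

\section{Equidistribution implies relative property (T)}\label{sec-T}

Fix an $(N,\ep)$-equidistributed bundle with $\ep<1$. Constants that may depend on the bundle are written $C_*$. Suppose that $(G,H)$ does not have relative property (T). Then there is an orthogonal representation $\pi$ of $G$ on a real Hilbert space $V$ that has almost invariant vectors but no nonzero $H$-invariant vector. Let $\xi\in V$ be a unit vector, and let $\eta$ be its largest displacement under a fixed finite generating set of $G$. We can make $\eta$ as small as we wish.

\subsection{A penalized Dirichlet problem}
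The representation defines a flat bundle over the total space, and ``section'' refers to this bundle. For each vertex $z$, fix a smooth probability measure supported in a small disc of $S_z$, and a path from the disc to the base point. Averaging and parallel transport define a linear map $L=L_z$ from sections over $S_z$ to $V$. The Poincar\'e inequality gives $\|u\|\le C_*(\|du\|+\|Lu\|)$, where norms of sections and forms are $L^2$ norms.

Give $S_z$ its own conformal structure or, at a hub, one of the structures $S_z(s)$. For $\lambda>0$ there is a unique section $u$ that minimizes
\begin{equation}\label{energy}
\|du\|^2+\lambda\|Lu-\xi\|^2 .
\end{equation}
It is smooth and depends linearly on $\xi$. Comparison with the zero section gives
\begin{equation}\label{apriori}
\|du\|^2\le\lambda,\qquad\|Lu-\xi\|\le1 .
\end{equation}
Let $\alpha$ be the $(1,0)$-part of $du$, so that $\|du\|^2=2\|\alpha\|^2$. We shall integrate over $0<\lambda<\lambda_0$ against $d\lambda/\lambda^2$, where $\lambda_0$ is small.

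\begin{lemma}\label{lem-mass}
$\displaystyle 1-C_*\eta^2/\lambda_0\le\int_0^{\lambda_0}\|du\|^2\,\frac{d\lambda}{\lambda^2}\le1$.
\end{lemma}

\begin{proof}
Define a bounded operator $P\ge0$ on $V$ by $\langle Pv,v\rangle=\min\{\|du\|^2:Lu=v\}$. It is injective, because there are no nonzero parallel sections. A section built from the $H$-translates of $\xi$ by a partition of unity shows that $\langle P\xi,\xi\rangle\le C_*\eta^2$. The minimizer of \eqref{energy} has $Lu=\lambda(P+\lambda)^{-1}\xi$, so $\|du\|^2=\lambda^2\langle P(P+\lambda)^{-2}\xi,\xi\rangle$. Since $P$ is injective, the spectral theorem shows that the integral equals $1-\langle P(P+\lambda_0)^{-1}\xi,\xi\rangle$.
\end{proof}

\subsection{Variation at a hub}
Fix a hub $b$ and $\lambda>0$. Let $u_s$ and $\alpha_s$ be the solutions on $S_b(s)$; they depend smoothly on $s\in\Omega$. Extend the inner product of $V$ to a complex bilinear form $(\cdot,\cdot)$, and use it in wedge products. For a form $\theta=a\,(dz+\mu_s\,d\bar z)$ on $U$ put
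$$T_s(\theta)=i\int_U(a,a)\,\partial_s\mu_s\;d\bar z\wedge dz .$$
Let $T(s)$ be the sum of $T_s(\iota_x^*\alpha_s)$ over $x\in X_b$. We write $\|\cdot\|_U$ and $\|\cdot\|_B$ for norms over all the copies of $U$ and of $B$.

\begin{lemma}\label{lem-hub}
We have
$$\partial_{\bar s}T\ge2\|\partial_{\bar s}\alpha_s\|^2\qquad\text{and}\qquad\|\partial_s\alpha_s\|+\|\partial_{\bar s}\alpha_s\|\le C\|\alpha_s\|_U.$$
\end{lemma}

\begin{proof}
Since $*du=-2i\alpha+i\,du$, the Euler-Lagrange equation of \eqref{energy} is
\begin{equation}\label{EL}
2i\int d\varphi\wedge\alpha_s=\lambda\,(Lu_s-\xi,L\varphi)
\end{equation}
for all complex sections $\varphi$. Put $w=\partial_su_s$, $\gamma=\partial_s\alpha_s$ and $\beta=\partial_{\bar s}\alpha_s$. Then $dw=\gamma+\bar\beta$. As $\mu_s$ is holomorphic in $s$, locally
$$\beta=\partial_{\bar s}a\,(dz+\mu_sd\bar z),\qquad\gamma=\partial_sa\,(dz+\mu_sd\bar z)+a\,\partial_s\mu_s\,d\bar z .$$
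So $\beta$ has type $(1,0)$ on $S_b(s)$, $\|\gamma^{0,1}\|\le C\|\alpha_s\|_U$, and $\partial_{\bar s}T=2i\int\gamma\wedge\beta$. Differentiate \eqref{EL} in $\bar s$ and take $\varphi=w$. This gives $2i\int dw\wedge\beta=\lambda\|Lw\|^2$, and therefore
$$\partial_{\bar s}T=2i\int(dw-\bar\beta)\wedge\beta=\lambda\|Lw\|^2+2\|\beta\|^2 .$$
This proves the first claim. The left side is at most $2\|\gamma^{0,1}\|\|\beta\|$, so $\|\beta\|\le\|\gamma^{0,1}\|$. The $(1,0)$- and $(0,1)$-parts of the exact form $dw$ have equal norms, so $\|\gamma^{1,0}\|=\|\gamma^{0,1}+\bar\beta\|\le2\|\gamma^{0,1}\|$.
\end{proof}

\subsection{Comparison along an edge}
Write $u_v,\alpha_v$ for the solutions at a junction $v$.

\begin{lemma}\label{lem-edge}
Let $e$ join the hub $b$ to a junction $v$ of type $s$. Then
$$\int_0^{\lambda_0}\|du_s-\phi_e^*du_v\|^2\frac{d\lambda}{\lambda^2}\le C\int_0^{\lambda_0}\|m_e\,du_v\|^2\frac{d\lambda}{\lambda^2}+C_*(\lambda_0+\eta^2).$$
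\end{lemma}

\begin{proof}
The section $u'=\phi_e^*u_v$ minimizes a functional of the form \eqref{energy} on $S_b$, with three changes. The inner product $\langle\cdot,\cdot\rangle'$ on forms comes from the pulled-back conformal structure. The averaging operator $L'$ uses another disc, which we join to the disc of $L$ by a path in $S_b$; thus $\|(L'-L)\varphi\|\le C_*\|d\varphi\|$. The target vector is $\xi'=\pi(g_e)\xi$ for a fixed $g_e\in G$.

By linearity and the upper bound in Lemma \ref{lem-mass}, replacing $\xi$ by $\xi'$ in the definition of $u_s$ costs at most $C_*\eta^2$. Make this replacement and put $w=u_s-u'$. Testing both Euler-Lagrange equations against $w$ gives
\begin{multline*}
\|dw\|^2+\lambda\|Lw\|^2=\langle du',dw\rangle'-\langle du',dw\rangle\\
+\lambda\langle L'u'-\xi',(L'-L)w\rangle+\lambda\langle(L'-L)u',Lw\rangle .
\end{multline*}
By \eqref{apriori} the right side is at most
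$$C\|m_e\,du_v\|\|dw\|+C_*\lambda\|dw\|+C_*\lambda^{3/2}\|Lw\|.$$
Hence $\|dw\|^2\le C\|m_e\,du_v\|^2+C_*\lambda^2$. Now integrate.
\end{proof}

\subsection{Proof of Theorem \ref{thm-T}}
Let $n_h$ be the number of hubs. For a quantity $f$ that depends on $b$ and $\lambda$, put
$$\operatorname{Av}f=\frac2{\rho\, n_h}\sum_b\int_0^{\lambda_0}f\,\frac{d\lambda}{\lambda^2}.$$
Let $\HH$ be the Hilbert space of families, indexed by $(b,\lambda)$, of forms on the copies of $U$ in $S_b$. Its squared norm is $\operatorname{Av}\|\cdot\|_U^2$, taken in the conformal structure at $s=0$. The forms $\alpha_s$ define $\ba(s)\in\HH$. Put $\bT(s)=\operatorname{Av}T(s)$.

Choose $\lambda_0$, and then $\eta$, so small that each term involving $C_*$ below contributes at most $\ep$. We claim that for $s\in P_N$,
\begin{equation}\label{ports}
\|\ba(s)\|\le C,\qquad\big|\,\|\ba(s)|_B\|^2-A(s)\big|\le C\sqrt\ep,\qquad|\bT(s)|\le C\sqrt\ep .
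\end{equation}

By (E2) and Lemma \ref{lem-mass}, hubs whose neighbor of type $s$ is not full contribute $O(\ep)$ to all the averages involved. By Lemma \ref{lem-edge}, (E3) and Lemma \ref{lem-mass}, the vector $\ba(s)$ is within $C\sqrt\ep$ of the vector defined by the forms $\phi_e^*\alpha_v$. So it is enough to prove \eqref{ports} for the latter forms.

Let $v$ be a full junction of type $s$. For a frame $x$ on $S_v$ put $\theta_x=(\iota_x\Theta_s)^*\alpha_v$. By (E1), we must sum the three functions
$$\psi_1(x)=\|\theta_x\|_U^2,\qquad\psi_2(x)=\|\theta_x\|_B^2,\qquad\psi_3(x)=T_s(\theta_x)$$
over the frames $x_e$. As $x$ varies over $T^1S_v$, the image under $\iota_x$ of any fixed frame of $\D$ is distributed according to $\vol$. Consequently
$$\int\psi_1\le C\|\alpha_v\|^2,\qquad\int\psi_2=A(s)\|\alpha_v\|^2,\qquad\int\psi_3=0 .$$
The last integral vanishes because the quadratic differential $(\alpha_v,\alpha_v)$ has mean zero on every unit tangent circle.

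The Laplacian of $u_v$ is $\lambda$ times a section of $C^3$ norm at most $C_*$. By interior elliptic estimates, $|\psi_i|+|\nabla\psi_i|$ is bounded on the unit ball about $x$ by $C_*\lambda^2$ plus $C$ times the squared norm of $\iota_x^*\alpha_v$ on a fixed ball of $\D$. So (E4) gives
$$\Big|\sum\psi_i(x_e)-\rho q\int\psi_i\Big|\le C\ep\rho q\,\|\alpha_v\|^2+C_*\lambda^2 .$$
The number of full junctions of type $s$ lies between $(1-\ep)n_h/q$ and $n_h/q$. Summing over them and using Lemma \ref{lem-mass} proves \eqref{ports}.

By Lemma \ref{lem-hub} and Gronwall's inequality, $\|\alpha_s\|_U\le C\|\alpha_0\|_U$ on $\Omega$. Hence $\ba$ and $\bT$ are bounded by $C$ and $C$-Lipschitz on $\Omega$. Put $\ep'=\sqrt\ep+1/N$. Then $|\bT|\le C\ep'$ on $\partial\Omega$. By Lemma \ref{lem-hub} and Stokes' theorem,
$$2\int_\Omega\|\partial_{\bar s}\ba\|^2\le\int_\Omega\partial_{\bar s}\bT=\frac1{2i}\int_{\partial\Omega}\bT\,ds\le C\ep'.$$
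Since $\partial_{\bar s}\ba$ is bounded, its $L^3$ norm is at most $C\ep'^{1/3}$. The Cauchy kernel lies in $L^{3/2}$. So, by the Cauchy-Pompeiu formula, $\ba|_B$ is uniformly within $C\ep'^{1/3}$ of a function $\mathbf f:\Omega\to\HH$ that is continuous on $\Omega$ and holomorphic inside.

Write $\mathbf f=\sum\mathbf f_ks^k$. The mean of $\|\mathbf f\|^2$ over the circle $|s|^2=t$ is $\sum\|\mathbf f_k\|^2t^k$, which is convex in $t$. By \eqref{ports} and the Lipschitz bound, this mean is within $C\ep'^{1/3}$ of $A(\sqrt t)$ for $t=0,\tau,2\tau$. For $N$ large and $\ep$ small, independently of the bundle, this contradicts \eqref{concave}. \qed

\section{Volume-preserving flows}\label{sec-flows}

We now begin the proof of Theorem \ref{thm-exist}. Equidistribution is needed at every value of $s$. We obtain it from a measure on surfaces with frames that is preserved by a close approximation of the deformation.

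\subsection{Regular surfaces}
Let $\PP_g$ be the Weil-Petersson probability measure on the moduli space of genus $g$. We use three facts.
\begin{enumerate}
\item[(a)] As $g\to\infty$, the lengths of the primitive closed geodesics converge in law, on each bounded interval, to a Poisson process of intensity $(\cosh t-1)\,dt/t$ \cite[Theorem 4.1]{MP}.
\item[(b)] For fixed $L$, with probability tending to $1$, the primitive closed geodesics of length at most $L$ are simple and have disjoint embedded collars of width $L$ \cite{MoT}.
\item[(c)] The expected number of simple closed geodesics of length at most $L$ is $O(L^2e^L)$, uniformly in $g$ and $L\geq 1$. This follows from Mirzakhani's integration formula and the volume bounds of \cite[Section 3]{Mir}.
\end{enumerate}

Let $\ell$ be a large integer. Choose a smooth function $p\ge0$ with $p=2\ell$ on $[0,\ell]$, $p=0$ on $[3\ell^2,\infty)$ and $|p'|\le1/\ell$. Put
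$$\varpi(S)=\exp\Big(-\sum_\gamma p(\operatorname{length}\gamma)\Big),$$
where $\gamma$ runs over primitive closed geodesics. Let $\nu$ be the probability measure proportional to $\varpi\,\PP_g$. The weight suppresses short geodesics, but it varies slowly.

\begin{defn}
A surface is \textbf{regular} if
\begin{enumerate}
\item[(R1)] its systole exceeds $\ell$;
\item[(R2)] distinct lifts to the universal cover of closed geodesics of length at most $4\ell^2$ are at distance at least $\ell$;
\item[(R3)] for every integer $L\ge1$ it has at most $e^{2L}$ simple closed geodesics of length at most $L$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem-regular}
$\lim_{\ell\to\infty}\limsup_{g\to\infty}\nu(S\text{ is not regular})=0$.
\end{lemma}

\begin{proof}
Fix $\ell$. By (a), the mean of $\varpi$ has a positive limit, so $\nu\le C_\ell\PP_g$ for large $g$. By (a) again, under $\nu$ the lengths converge to a Poisson process of intensity $e^{-p(t)}(\cosh t-1)\,dt/t$. So (R1) fails with limiting probability at most $e^{-\ell}$, and (R2) follows from (b). For any fixed $L_1$, Markov's inequality shows that (R3) fails for some $\ell<L\le L_1$ with limiting probability at most $\sum_{L>\ell}e^{-L}$. By (c), it fails for some $L>L_1$ with probability $O(C_\ell\sum_{L>L_1}L^2e^{-L})$. Let $L_1\to\infty$.
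\end{proof}

\subsection{The model flows}
A \textbf{TT tensor} is a trace-free, divergence-free symmetric 2-tensor; equivalently, it is the real part of a holomorphic quadratic differential. The average of a TT tensor on $\D$ over the rotations about $0$ is zero.

\begin{lemma}\label{lem-modelflow}
There are a TT tensor $K$, a trace-free symmetric tensor $K^c$ supported in a fixed ball, and a vector field $Y$ on $\D$, all depending smoothly on $(s,t)\in\Omega\times[0,1]$, with the following properties.
\begin{enumerate}
\item $\Lie_Yh_0=K$, $Y(0)=0$, and $|\nabla^jK|\le C_j|s|e^{-2d(0,\cdot)}$ for all $j\geq 0$.
\item $K$ and $K^c$ have the same pairing with every bounded TT tensor, and the rotational average of $K^c$ is zero.
\item The flow $F_{s,t}$ of $Y$ in the variable $t$ is smooth on $\overline\D$, agrees with $\Theta_{ts}$ on $\partial\D$, and has conformal derivative along $\partial\D$. At distance $r$ from $0$, the map $\Theta_s^{-1}F_{s,1}$ is $O(e^{-2r})$-close to the identity in the hyperbolic $C^1$ sense.
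\end{enumerate}
\end{lemma}

\begin{proof}
The field $Z=(\partial_t\Theta_{ts})\circ\Theta_{ts}^{-1}$ is tangent to $\partial\D$ and holomorphic near it. Let $K^c$ be the trace-free part of $\Lie_Zh_0$, and let $K$ be its Bergman projection to the TT tensors. Then $K=\operatorname{Re}(\varphi\,dz^2)$ with $\varphi$ holomorphic near $\overline\D$, which gives the decay in (1).

The difference $K^c-K$ is infinitesimally trivial. So there is a field $Y$, equal to $Z$ on $\partial\D$, such that $K$ is the trace-free part of $\Lie_Yh_0$ \cite{Ahl}. Here $\bar\partial Y$ is a constant multiple of $(1-|z|^2)^2\bar\varphi$, so $Y$ is smooth on $\overline\D$. It is odd, so $Y(0)=0$. The linearized curvature equation gives $(\Delta-2)\dv Y=0$. As $\dv Y$ is bounded, it vanishes, and $\Lie_Yh_0=K$. Subtracting from $K^c$ its rotational average changes no pairing with a TT tensor, and gives (2).

The Beltrami coefficient of $F_{s,t}$ is $O((1-|z|)^2)$. So $\Theta_s^{-1}F_{s,1}$ is the identity on $\partial\D$ and satisfies the Cauchy-Riemann equation to second order there. Hence it has the same 2-jet as the identity along $\partial\D$. This gives (3).
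\end{proof}

\subsection{The divergence estimate}
Let $\LL_n$ be the moduli space of surfaces of genus $g$ with $n$ frames $x_1,\dots,x_n$. Give it the Weil-Petersson volume times $\vol^n$. We regard the Weil-Petersson metric as the quotient of the $L^2$ metric on hyperbolic metrics $h$ on a fixed smooth surface; the horizontal vectors are the TT tensors \cite{Tro}.

A TT tensor $k$ has a \textbf{horizontal lift} to $\LL_n$: put $\dot h=k$, keep the base points of the frames fixed, and put $\dot x_i=-\frac12h^{-1}k\,x_i$. Since $k$ is trace-free, horizontal transport preserves $\vol^n$. It also commutes with rotation of the frames.

For a frame $x$, let $k_x$ be the TT tensor obtained by pushing $K$ forward under $\iota_x$ and summing over the sheets. Let $\Xi_i$ be the vector field on $\LL_n$ given by the horizontal lift of $k_{x_i}$.

\begin{lemma}\label{lem-div}
As the systole tends to infinity, $\dv\Xi_i\to0$, uniformly in $g$, $n$, $s$, $t$ and the frames.
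\end{lemma}

\begin{proof}
Write $x=x_i$. Choose local orthonormal vector fields $e_a$ on Teichm\"uller space whose covariant derivatives vanish at $S$, and let $\tilde e_a$ be their horizontal lifts. By Lemma \ref{lem-modelflow}(2),
$$\Xi_i=\sum_a c_a\tilde e_a,\qquad c_a=\int_\D\langle K^c,\iota_x^*e_a\rangle,$$
and over $S$ we have $\dv\Xi_i=\sum_a\tilde e_a(c_a)$.

Move along $\tilde e_a$ and write $k=e_a$. Differentiating $\tr k=0$ and $\dv k=0$ gives $\tr\dot k=|k|^2$ and $\dv\dot k=\frac34d|k|^2$. The covariant derivative of $k$ is the TT part of $\dot k$, and it vanishes. The trace-free Hessian satisfies $\dv\Hess^0f=\frac12d(\Delta f-2f)$ and is orthogonal to the TT tensors. Therefore
$$\dot k=\tfrac12|k|^2h+\Hess^0f_a,\qquad(\Delta-2)f_a=\tfrac12|e_a|^2 .$$
Meanwhile $\iota_x$ moves by the vector field $\zeta(k)$ on $\D$ determined by $\Lie_{\zeta}h_0=-\iota_x^*k$, $\zeta(0)=0$ and the symmetry of $\nabla\zeta(0)$. On any ball about $0$, this field depends linearly and continuously on the restriction of $\iota_x^*k$ to the ball. With $f=\sum f_a$ we obtain
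\begin{equation}\label{div}
\dv\Xi_i=\int_\D\langle K^c,\Hess^0(f\circ\iota_x)\rangle+\sum_a\int_\D\langle K^c,\Lie_{\zeta(e_a)}\iota_x^*e_a\rangle .
\end{equation}

The kernel $\sum_ae_a\otimes e_a$ is the Poincar\'e series of the corresponding Bergman kernel of $\D$. The latter is invariant under orientation-preserving isometries, and decays like $e^{-2d}$ together with its derivatives. So, as the systole grows, the pullback of $\sum e_a\otimes e_a$ by $\iota_x$ converges to the kernel of $\D$, smoothly on compact sets and uniformly in $x$.

In particular $\sum|e_a|^2$ converges uniformly to a constant. By the maximum principle so does $f$. Integration by parts shows that the first term of \eqref{div} tends to zero. The second term converges to the same expression formed with the kernel of $\D$. That limit is linear in $K^c$ and is unchanged when $K^c$ is rotated. It vanishes because $K^c$ has rotational average zero.
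\end{proof}

\subsection{Simultaneous flows}
Fix $\rho>0$. Let $\XX$ be the probability space of pairs $(S,X)$, where $S$ has law $\nu$ and $X$ is a Poisson process on $T^1S$ of intensity $\rho\vol$. A frame $x\in X$ is \textbf{$D$-isolated} if, in the universal cover, the base point of a lift of $x$ is at distance greater than $D$ from the base points of all other lifts of frames of $X$.

\begin{prop}\label{prop-flow}
Each $(S,X)$ determines hyperbolic metrics $h_{s,t}$ on $S$ and frames $x_{s,t}$ with fixed base points, for $x\in X$, $s\in\Omega$ and $t\in[0,1]$. At $t=0$ they are the given ones. For each $s$, the time one map $\Phi_s:\XX\to\XX$ is a measure-preserving bijection. Moreover:
\begin{enumerate}
\item $\partial_th_{s,t}=\sum_{x\in X}\chi_x\,k_{x_{s,t}}$, where $\chi_x\in[0,1]$ vanishes unless $x$ is $1$-isolated in $h_{s,t}$, and equals $1$ if $x$ is $2$-isolated. Any two of the metrics $h_{s,t}$ are $\frac54$-bi-Lipschitz.
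\item Suppose that one of the metrics is regular, and that $x$ is $D$-isolated in one of the metrics. Let $f_{s,t}:\D\to\D$ be the lift of the identity from the chart $\iota_x$ to the chart $\iota_{x_{s,t}}$ that fixes $0$. Then $f_{s,t}\to F_{s,t}$ in $C^1$ on compact sets as $D,\ell\to\infty$, uniformly in all other data.
\end{enumerate}
\end{prop}

\begin{proof}
The area of $S$ is constant, so we may condition on $|X|=n$ and work on $\LL_n$, with its volume weighted by $\varpi$. Choose a smooth $\chi:\R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Let $\chi_i$ be the product of the values of $\chi$ at the distances from a lift of $x_i$ to all other lifts of frames. The weighted divergence of $\chi_i\Xi_i$ is
$$\delta_i=\chi_i\dv\Xi_i+\Xi_i\chi_i+\chi_i\,\Xi_i\log\varpi .$$
Let $\partial_{\theta_i}$ generate the rotation of $x_i$. These rotations preserve the measure, and the average of $\chi_i\Xi_i$ under them is zero. So $\delta_i$ has mean zero in $\theta_i$. Let $\omega_i$ be the primitive of $-\delta_i$ in $\theta_i$ that has mean zero. Let $\omega=\omega(s,t)$ be the angular velocity of $Y$ at $0$. The smooth time-dependent field
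$$\sum_i\big(\chi_i\Xi_i+(\omega_i-\omega)\partial_{\theta_i}\big)$$
has weighted divergence zero. We use its flow.

The lifts of frames with $\chi_i>0$ are $1$-separated. So Lemma \ref{lem-modelflow}(1) gives $|\partial_th|=O(|s|)$ with an absolute constant, and (1) holds since $\tau$ is small. By Mumford compactness the flow exists for $t\in[0,1]$, in both directions.

For (2), note that by (1) and the Morse lemma the following hold in all the metrics, once $D$ and $\ell$ are large: $x=x_i$ is $D/2$-isolated; the systole is at least $\ell/2$; and the lifts $\tilde\gamma$ of closed geodesics of length at most $3\ell^2$ are $1$-separated. Thus $\chi_i$ is locally equal to $1$, and for every angle of $x_i$,
$$|\Xi_i\log\varpi|\le\frac C\ell\sum_{\tilde\gamma}\int_{\tilde\gamma}e^{-2d(\tilde x,\cdot)}\le\frac C\ell .$$
Together with Lemma \ref{lem-div} this shows that $\omega_i\to0$ as $\ell\to\infty$.

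Let $Y'$ be the field that generates $f_{s,t}$. Then $Y'(0)=0$, and the angular velocity of $Y'$ at $0$ is $\omega-\omega_i$. Also $\Lie_{Y'}h_0$ is $K$ plus the contributions of the other lifts, and these tend to zero smoothly on compact sets as $D\to\infty$. On a ball, a vector field depends continuously on its Lie derivative of the metric and on its value and angular velocity at the center. So $Y'\to Y$, and (2) follows.
\end{proof}

We record a consequence of (1). If $\chi_x$ is ever nonzero, then $x$ is $\frac12$-isolated in all the metrics. Moreover the contribution of a lift $\tilde x$ to $|\partial_th_{s,t}|$ at a point $y$ is at most
\begin{equation}\label{decay}
Ce^{-\frac85d(\tilde x,y)},
\end{equation}
where $d$ may be measured in any one of the metrics.

\section{Stars and edge maps}\label{sec-stars}

Conditions (E3) and (E4) must hold everywhere on a surface of very large area, with $q$ independent of the genus. Independent Poisson processes would not achieve this. Pairwise independent ones can.

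\subsection{Stars}

\begin{lemma}\label{lem-star}
Let $0<\delta<\frac1{10}$ and $D\geq 1$, and let $\rho$ be small in terms of $\delta$ and $D$. There is $q$ with the following property. For every $S$ of systole greater than $10D$, there are a partition of $T^1S$ into cells $\mathfrak c$ of diameter at most $\delta$, and pairwise independent Poisson processes $X_1,\dots,X_q$ of intensity $\rho\vol$, such that almost surely, for every cell $\mathfrak c$:
\begin{enumerate}
\item at most $(1+\delta)\rho q\vol(\mathfrak c)$ of the $X_j$ meet $\mathfrak c$;
\item at least $(1-\delta)\rho q\vol(\mathfrak c)$ of the $X_j$ have a $2D$-isolated frame in $\mathfrak c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the Voronoi cells of a maximal $\delta/2$-separated set. Their volumes are bounded below in terms of $\delta$. Call two cells neighbors if their projections to $S$ are within distance $2D$. Assign integers $n(\mathfrak c)\ge2$, bounded in terms of $\delta$ and $D$, so that neighbors get different integers.

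Let $q$ be a large prime. Choose $a_{\mathfrak c},b_{\mathfrak c}\in\Z/q$ and $r_{\mathfrak c,j}\in[0,1)$, all uniformly and independently, and put
$$u_{\mathfrak c}(j)=\big(a_{\mathfrak c}+b_{\mathfrak c}j+j^{n(\mathfrak c)}+r_{\mathfrak c,j}\big)/q\in\R/\Z .$$
For $j\ne j'$, the variables $u_{\mathfrak c}(j)$ and $u_{\mathfrak c}(j')$ are uniform and independent. Divide $\R/\Z$ into three arcs whose lengths are the Poisson probabilities of having zero, one, and more than one frame in $\mathfrak c$. Let $u_{\mathfrak c}(j)$ decide which case occurs for $X_j$. Given these decisions, sample the sets $X_j\cap\mathfrak c$ independently from the conditional laws. The $X_j$ are then pairwise independent Poisson processes.

Let $\mathfrak c,\mathfrak c'$ be neighbors. A fixed nontrivial integer combination of their two polynomials has degree at least two modulo $q$ when $q$ is large, and its exponential sum is $O(\sqrt q)$ by Weil's bound. So, as $q\to\infty$, the pairs $(u_{\mathfrak c}(j),u_{\mathfrak c'}(j))$ equidistribute in the torus, uniformly over all the random choices. Thus frequencies in $j$ of events that concern one cell or two neighbors converge uniformly to their probabilities. This gives (1). For (2), take the frequency of having exactly one frame in $\mathfrak c$, and subtract the frequencies of meeting both $\mathfrak c$ and a neighbor. The limit is at least $(1-C\rho e^{2D})\rho\vol(\mathfrak c)$.
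\end{proof}

Let $S$ have law $\nu$. If $S$ is regular, choose $X_1,\dots,X_q$ as in Lemma \ref{lem-star}, measurably in $S$, and permute them uniformly at random. Otherwise choose them independently. We call $(S,X_1,\dots,X_q)$ a \textbf{star}. Each $(S,X_j)$ has the law of $\XX$.

\subsection{Edge maps}
Given $(S,X)$, let $X^D$ be its set of $D$-isolated frames, and form $S(s)$ using $X^D$.

\begin{lemma}\label{lem-edgemap}
Given $\delta$, the following holds for all large $D$ and $\ell$. Let $(S',X')=\Phi_s(S,X)$ with $S'$ regular. There is a $\frac53$-quasiconformal diffeomorphism $\phi:S(s)\to S'$, homotopic to the identity, such that $\phi\circ\iota_x=\iota_{x_{s,1}}\circ\Theta_s$ on $U$ for all $x\in X^D$. The modulus $m$ of the Beltrami differential of $\phi^{-1}$ satisfies
$$m(y)\le C\sum_{\tilde x}w(x)\,e^{-\frac32d(\tilde x,y)}.$$
Here the sum is over lifts of frames of $X'$, and distances are measured in $S'$. The weight $w(x)$ is $\delta$ if $x$ is $2D$-isolated, $1$ if $x$ is $\frac12$-isolated but not $2D$-isolated, and $0$ otherwise.
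\end{lemma}

\begin{proof}
Choose a large $r$ with $e^{-r/20}\le\delta$, and take $D$ and $\ell$ large in terms of $r$. Let $x\in X^D$. By Proposition \ref{prop-flow}(2) and Lemma \ref{lem-modelflow}(3), the map $\Theta_s^{-1}f_{s,1}$ is $O(e^{-2r})$-close to the identity in $C^1$ on the annulus between radii $r$ and $r+1$. In the charts $\iota_x$ and $\iota_{x_{s,1}}$, let $\phi$ be $\Theta_s$ on the ball of radius $r$, and interpolate between $\Theta_s$ and $f_{s,1}$ on the annulus. Outside these balls of radius $r+1$, let $\phi$ be the identity. This is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. Its dilatation is at most $(5/4)^2<5/3$.

On the inner balls $m=0$. On the annulus about $x$ we have $m\le Ce^{-2r}\le Ce^{-\frac85d(\tilde x,y)}$. Outside the balls, $m$ is bounded by a constant times the sum of the terms \eqref{decay} over the $\frac12$-isolated frames. A frame that is $2D$-isolated in $S'$ comes from $X^D$. So, outside the inner balls, its lifts satisfy $d(\tilde x,y)\ge r/2$, and hence $e^{-\frac85d}\le\delta e^{-\frac32d}$.
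\end{proof}

\begin{cor}\label{cor-star}
Let $(S',X_1,\dots,X_q)$ be a star with $S'$ regular. Regard $S'$ as a junction of type $s$. Take as its hubs the pairs $\Phi_s^{-1}(S',X_j)$ with their $D$-isolated frames, and take the edge maps from Lemma \ref{lem-edgemap}. Then (E1) holds, and (E3) and (E4) hold with $C\delta$ in place of $\ep$.
\end{cor}

\begin{proof}
The frames $x_e$ from the $j$th hub belong to $X_j$, include all its $2D$-isolated frames, and lie in distinct cells. So (E4) follows from Lemma \ref{lem-star}. The same lemma shows that the total weight $w$ in a cell $\mathfrak c$, summed over $j$, is at most $4\delta\rho q\vol(\mathfrak c)$. Since $e^{-\frac32d}$ is integrable on the hyperbolic plane, (E3) follows.
\end{proof}

\section{Flaring in a random tree of surfaces}\label{sec-flare}

\subsection{Expansion across one hub}

\begin{lemma}\label{lem-expand}
Fix $N$. For every sufficiently small $\rho$ there are $c\in(0,\frac12)$ and $L_0$ such that the following holds for all large $\ell$ and all $g$. Let $S$ be regular, let $X$ be Poisson on $S$, and let $(S',X')=\Phi_{s'}\Phi_s^{-1}(S,X)$, where $s\ne s'$ lie in $P_N$. Let $\sigma$ be a geodesic segment in $\til S$, of length $L\ge L_0$, at distance at least $1$ from its other translates. Let $L'$ be the distance between its endpoints in $\til S'$. Then
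$$\PP\big(L'<(1+c)L\big)\le e^{-cL}.$$
\end{lemma}

\begin{proof}
\emph{The model.} Let $\vartheta$ be the restriction of $\Theta_{s'}\Theta_s^{-1}$ to $\partial\D$. For a geodesic with endpoints $a,b\in\partial\D$ put
$$J(a,b)=\log\frac{|\vartheta(a)-\vartheta(b)|^2}{|\vartheta'(a)|\,|\vartheta'(b)|\,|a-b|^2}.$$
The map $F=F_{s',1}F_{s,1}^{-1}$ has boundary values $\vartheta$ and conformal derivative along $\partial\D$. So $J(a,b)$ is the limit of $d(Fy,Fy')-d(y,y')$ as $y\to a$ and $y'\to b$. We have $J=O(|a-b|^2)$, so $J$ is integrable for the Liouville measure $|da|\,|db|/|a-b|^2$.

In angular coordinates, $(e^{-J}-1)/|a-b|^2$ is the derivative in $b$ of the smooth periodic function
$$\tfrac12\cot\tfrac{b-a}2-\tfrac12\vartheta'(a)\cot\tfrac{\vartheta(b)-\vartheta(a)}2 .$$
Hence $\int(e^{-J}-1)=0$. By Lemma \ref{lem-nonmob}, $J$ is not identically zero. Therefore
$$\int J=\int(J+e^{-J}-1)>0 .$$
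For a frame $\tilde x$ on $\til S$, let $J(\tilde x)$ be the value of $J$ on the complete geodesic containing $\sigma$, read in the chart of $\tilde x$. The integral of $J(\tilde x)$ over the frames within distance $r$ of that geodesic, per unit length, is a number $a_r$. As $r\to\infty$, it converges to a positive multiple $a_\infty$ of $\int J$.

\emph{Contributions of the frames.} Follow the path of metrics from $S$ to $S'$, and let $\sigma_t$ be the geodesic between the endpoints of $\sigma$. The derivative of its length is $\frac12\int_{\sigma_t}\dot h(\dot\sigma_t,\dot\sigma_t)$. By Proposition \ref{prop-flow}(1) we can write $L'-L=\sum_{\tilde x}I(\tilde x)$, with one term for each lift of a frame of $X$. Only $\frac12$-isolated frames contribute. By the Morse lemma $\sigma_t$ stays within a bounded distance of $\sigma$, so \eqref{decay} gives
$$|I(\tilde x)|\le Ce^{-\frac85d(\tilde x,\sigma)}.$$

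Given $r$ and $D'$, let $\Sigma$ be the set of frames within distance $r$ of $\sigma$ and at distance at least $D'$ from both its endpoints. If $D'$ and $\ell$ are large in terms of $r$, then
$$|I(\tilde x)-J(\tilde x)|\le e^{-2r}\quad\text{for all $D'$-isolated }\tilde x\in\Sigma .$$
Indeed, as $D',\ell\to\infty$, the maps of Proposition \ref{prop-flow}(2) converge to the model flows. They are uniformly bi-Lipschitz, so the convergence extends to $\overline\D$. Along a subsequence $\sigma$ converges to a complete geodesic, and the $\sigma_t$ converge to the corresponding geodesics of the model. Dominated convergence then gives $I-J\to0$.

Put $w'(x)=e^{-r/10}$ if $x$ is $D'$-isolated, $w'(x)=1$ for the other $\frac12$-isolated frames, and $w'(x)=0$ otherwise. Writing $C'$ for constants that depend on $r$ and $D'$, we have shown that $L'-L\ge Z-C'$, where
$$Z=\sum_{\substack{\tilde x\in\Sigma\\ D'\text{-isolated}}}J(\tilde x)-C\sum_{\tilde x}w'(x)\,e^{-\frac32d(\tilde x,\sigma)} .$$

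\emph{Concentration.} Take $\ell>2D'$. A given frame then fails to be $D'$-isolated with a probability $p_0\le C\rho e^{D'}$ that does not depend on its position. So
$$\E Z\ge\rho\Big((1-p_0)(a_rL-C')-C(e^{-r/10}+p_0)(L+1)\Big).$$
Choose $r$, then $D'$, and let $\rho$ be small. Then $\E Z\ge\rho a_\infty L/2$ for large $L$.

Let $\varphi(y)=\sum_{\tilde y}e^{-\frac32d(\tilde y,\sigma)}$ for $y\in S$. The translates of $\sigma$ are $1$-separated, so $\varphi\le C$. Also $\int_S\varphi\le C(L+1)$. Partition $S$ into the Voronoi cells of a maximal $1$-separated set. The parts of $X$ over these cells are independent. Changing the part over the cell of $y$ changes $Z$ by at most $C'\varphi(y)$, since only boundedly many $\frac12$-isolated frames are affected. The squares of these bounds sum to at most $C'L$. The bounded differences inequality \cite{McD} now gives $\PP(Z\le\E Z/2)\le\exp(-(\E Z)^2/C'L)$. As there are finitely many pairs $s,s'$, the lemma follows.
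\end{proof}

\subsection{The random tree}
Let $\mathbb T$ be the tree in which each hub has one neighboring junction of each type in $P_N$, and each junction has valence $q$. Label one hub by a random element of $\XX$. At its neighbor of type $s$, sample a star conditioned on one of its members being the image of this label under $\Phi_s$. Label the other $q-1$ hubs at that junction by the images of the other members under $\Phi_s^{-1}$. Continue outwards, sampling conditionally independently.

The maps $\Phi_s$ preserve the measure, and stars are exchangeable. So the law of the labelled tree does not depend on the starting point, and it is invariant under the type-preserving automorphisms of $\mathbb T$. The identity maps of Proposition \ref{prop-flow} make it a bundle over $\mathbb T$. Pairwise independence has the following consequence. Travel along a fixed path, and condition on all labels on it up to the surface at a junction. Then the member of that star which belongs to the next hub is a Poisson process on that surface.

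\begin{prop}\label{prop-flare}
There is $m$, depending only on $c$, such that for every path in $\mathbb T$ of length $4m$ that begins at a junction,
$$\lim_{\ell\to\infty}\limsup_{g\to\infty}\PP(\text{the path does not $16$-flare})=0 .$$
\end{prop}

\begin{proof}
Let $S_0,\dots,S_{2m}$ be the surfaces at the junctions of the path. Consecutive ones are $\frac54$-bi-Lipschitz. We fix $m$ at the end of the proof, and write $C_m$ for constants that depend on it. By the Morse lemma there is $R=R(m)\ge4$ with this property: if a segment in one $\til S_i$ is at distance at least $R-2$ from its other translates, then the segment with the same endpoints in any $\til S_j$ is at distance at least $1$ from its other translates.

\emph{Step 1: test segments.} Choose a maximal $1$-separated net in $S_i$, as a measurable function of $S_i$. A \emph{test segment} is a segment in $\til S_i$, considered up to translation, whose endpoints lie over the net and whose distance to the nearest other translate lies in $[R-2,R+2]$. Suppose $S_i$ is regular. Then test segments have length at least $\ell-R-2$.

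We claim that at most $C_me^{7L}$ of them have length at most $L$. Put $\hat L=2L+R+2$. The initial point of such a segment lies on an essential loop of length at most $\hat L$. A shortest essential loop at that point is simple. So the point is within $\hat L/2$ of a simple closed geodesic of length at most $\hat L$. By (R3) this leaves at most $Ce^{2\hat L}\hat Le^{\hat L/2}$ choices. There are at most $Ce^L$ choices for the other endpoint, which proves the claim.

\emph{Step 2: few steps fail to expand.} Fix a test segment in a regular $S_i$. Let $L_j$ be the distance between its endpoints in $\til S_j$. For $i\le j<2m$, put $Y_j=L_j$ if $S_j$ is regular and $L_{j+1}<(1+c)L_j$, and put $Y_j=0$ otherwise. For large $\ell$, Lemma \ref{lem-expand} applies at each step, so the conditional expectation of $e^{cY_j}$ given the past is at most $2$. Hence
$$\PP\Big(\sum_jY_j>\frac8cL_i\Big)\le4^me^{-8L_i}.$$
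Sum over all test segments, all $i$, and both directions along the path. By Step 1 the total is at most $C_me^{-\ell}$. By Lemma \ref{lem-regular} we may therefore assume that all the $S_j$ are regular and that every test segment satisfies
\begin{equation}\label{test}
L_{j+1}\ge(1+c)L_j-Y_j\quad(j\ge i),\qquad\sum_jY_j\le\frac8cL_i,
\end{equation}
together with the same statement in the reverse direction.

\emph{Step 3: arbitrary segments.} Take two points that are very far apart, in terms of $g$ and $m$. Let $d_j$ be their distance in $\til S_j$, and let $d_i$ be the smallest of these. By symmetry assume $i\le m$.

Cut the geodesic between the points in $\til S_i$ into successive pieces, each as long as possible subject to being at distance at least $R$ from its other translates. By an area bound, each piece has length at most $Cg$. Each piece except the last is at distance exactly $R$ from some translate. It therefore has length at least $\ell-R$, and it becomes a test segment when its endpoints are moved to the net.

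By the Morse lemma, $d_j$ differs from the sum of the lengths $L_j$ of these test segments by at most $C_m(d_i/\ell+g)$. This is at most $d_i/10m$ when $\ell$ and $d_i$ are large. Sum \eqref{test} over the pieces and over the steps from $m$ to $j$. With $A'=16/c+1$ we get
$$d_{j+1}\ge d_m+c\sum_{l=m}^jd_l-A'd_i\qquad(m\le j<2m).$$
If $d_m\ge2A'd_i$, then $d_l\ge d_m/2$ for all $l\ge m$, and so $d_{2m}\ge cm\,d_m/2$. Otherwise, provided $cm\ge A'$,
$$d_{2m}\ge(cm-A')d_i\ge(cm-A')\,d_m/2A'.$$
For $m$ large in terms of $c$, both cases give $d_{2m}\ge16d_m$.
\end{proof}

Put $n=2m+1$. Every path of length $2n$ in $\mathbb T$ contains a path as in Proposition \ref{prop-flare} whose center is at most one step, and whose ends are at most two steps, from its own. Since $(5/4)^3<2$, the longer path $8$-flares whenever the shorter one $16$-flares.

\section{Passing to a finite graph: Proof of Theorem \ref{thm-exist}}\label{sec-proof}

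We use the following theorem, which is due to Bowen \cite{Bow} and Elek-Lippner \cite{EL}; see \cite{BLS} for this form.

\begin{theorem}\label{sofic}
Every unimodular random rooted tree with labels is the local limit of finite labelled graphs. In particular, if there are finitely many labels, then for each radius the law of the labelled ball about a uniform vertex converges to the law of the labelled ball about the root.
\end{theorem}

\begin{rmk}[Dependence of constants]
We are given $N$ and $\ep$. Choose $\delta$ so that Corollary \ref{cor-star} gives (E3) and (E4) with $\ep/2$. Choose $D$ by Lemma \ref{lem-edgemap}. Choose $\rho$ small enough for Lemmas \ref{lem-star} and \ref{lem-expand}; these determine $q$ and $c$, and hence $m$ and $n$. None of these constants depends on $\ell$ or $g$. We choose $\ell$ next, and $g$ last.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
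Call a hub of the random tree \emph{good} if its neighbors carry regular surfaces, and every path of length $2n$ centered at it or at one of its neighbors $8$-flares. The number of these paths does not depend on $\ell$ or $g$. By Lemma \ref{lem-regular} and Proposition \ref{prop-flare}, we can fix $\ell$ so that, for all large $g$,
\begin{equation}\label{bad}
\PP(\text{a given hub is not good})<\frac{\ep\rho}{4q|P_N|}.
\end{equation}
Fix such a $g$. At each good hub keep only the $D$-isolated frames, and equip its edges with the maps of Lemma \ref{lem-edgemap}. Erase all data at the other hubs, on their edges, and at junctions that have no good neighbor.

Next we reduce to finitely many labels. The data at good hubs range over a relatively compact set, by Mumford compactness. So, given $\ep_1>0$, there are finitely many model hubs such that each good hub is the image of a model under a $(1+\ep_1)$-bi-Lipschitz diffeomorphism that matches the charts $\iota_x|_U$. Replace each good hub by such a model, and compose its edge maps with the diffeomorphism. For $\ep_1$ small compared with $\ep\rho$, the edge maps are $2$-quasiconformal, (E1) holds, and (E3) and (E4) hold at every junction that has $q$ good neighbors.

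Call two junctions of the same type equivalent if there is a bijection between their good neighbors that preserves the models, and a homeomorphism between their surfaces that commutes with the edge maps up to homotopy. Between two given surfaces there are only finitely many homotopy classes of $2$-bi-Lipschitz maps. So there are finitely many equivalence classes. Replace each junction, together with its edge maps, by a fixed representative of its class, using a uniformly chosen admissible bijection.

These replacements change each surface by a map homotopic to a $2$-bi-Lipschitz map, compatibly with the edge maps up to homotopy. So a path whose hubs are all good, and which $8$-flared before, still $2$-flares.

We now have a random labelling of $\mathbb T$ by a finite set. Its law is invariant under the type-preserving automorphism group, which is unimodular and has finitely many orbits of vertices. With a suitably chosen random root it is therefore a unimodular random rooted tree. Take a finite labelled graph that approximates it closely, by Theorem \ref{sofic}. Retain a hub if its labelled ball of radius $n+2$ occurs with positive probability around a good hub of $\mathbb T$. Let $\Gamma'$ consist of the retained hubs, their edges and their neighbors.

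As the approximation improves, the proportion of retained hubs that have a non-full neighbor in $\Gamma'$ converges to the conditional probability that a good hub has a non-good hub at distance two. By \eqref{bad} this is less than $\ep\rho$. So some component $\Gamma$ of $\Gamma'$ satisfies (E2). The other conditions of Definition \ref{def-equi} can be read off from the labelled balls, so the bundle over $\Gamma$ is $(N,\ep)$-equidistributed.

Finally, every path of length $2n$ in $\Gamma$ is centered at or next to a retained hub, lies in the ball of radius $n+2$ about that hub, and passes only through hubs labelled as good. So it $2$-flares. By Theorem \ref{BF}, the fundamental group of the bundle is hyperbolic.
\end{proof}

Together with Theorem \ref{thm-T}, this proves Theorem \ref{main}.

\section{Consequences}\label{sec-cons}

\subsection{Cube complexes, codimension one subgroups and fibering}

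\begin{proof}[Proof of Corollary \ref{cor-main}]
By relative property (T), $H$ has a fixed point in every affine isometric action of $G$ on a Hilbert space \cite{Jol}.

(1) An action on a CAT(0) cube complex gives such an affine action, in which squared displacement is proportional to combinatorial displacement \cite{NR}. So $H$ has bounded orbits. As $H$ is infinite, $G$ acts properly neither on a CAT(0) cube complex nor on a Hilbert space. Virtually special groups have the Haagerup property, so $G$ is not one.

(2) Let $K<G$ have codimension one. There is an infinite set $E\subset G/K$, with infinite complement, such that $E\triangle\gamma E$ is finite for all $\gamma\in G$. Then $G$ acts isometrically on the affine space $1_E+\ell^2(G/K)$. Let $f$ be a point fixed by $H$. The set $E'=\{f>1/2\}$ is $H$-invariant and differs from $E$ by a finite set. It is not $G$-invariant. So $E'\triangle\gamma E'$ is finite and non-empty for some $\gamma$, and it is $H$-invariant because $H$ is normal. Thus $H$ has a finite orbit in $G/K$, and by normality $K\cap H$ has finite index in $H$. It follows that the limit set of $K$ is all of $\partial G$. As $K$ has infinite index, it is not quasiconvex.

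(3) A homomorphism $G'\to\Z$ gives an action of $G'$ on $\R$ by translations. Inducing it to $G$ shows that $G'\cap H$ has bounded, hence trivial, image. So the homomorphism factors through a finite index subgroup of $Q$. By (1) and the cubulation of surface groups and hyperbolic 3-manifold groups, $Q$ is not abelian. A surjection from a non-abelian free group to $\Z$ has infinitely generated kernel. Hence so does every surjection $G'\to\Z$.
\end{proof}

\subsection{Combination along non-quasiconvex subgroups}

\begin{proof}[Proof of Corollary \ref{cor-amalgam}]
Let $G$ be as in Theorem \ref{main}, and let $t_1,t_2,\dots$ be a basis of $Q$. A finitely generated subgroup of $Q$ is quasiconvex in $Q$, hence convex cocompact. So its preimage in $G$ is hyperbolic \cite{FM,Ham}. Let $k$ be least such that the preimage of $\langle t_1,\dots,t_k\rangle$ is not virtually special. Closed hyperbolic 3-manifold groups are virtually special \cite{Agol}, so $k\ge2$. Let $G_1$ and $G_2$ be the preimages of $\langle t_1,\dots,t_{k-1}\rangle$ and $\langle t_k\rangle$. Both are hyperbolic and virtually special, and the preimage of $\langle t_1,\dots,t_k\rangle$ is $G_1\ast_HG_2$. The same proof works with ``virtually compact special'' throughout.
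\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{Ahl} L. Ahlfors, \emph{Some remarks on Teichm\"uller's space of Riemann surfaces}, Ann. of Math. 74 (1961).

\bibitem{BS} A. Beilinson and V. Schechtman, \emph{Determinant bundles and Virasoro algebras}, Comm. Math. Phys. 118 (1988).

\bibitem{BLS} I. Benjamini, R. Lyons and O. Schramm, \emph{Unimodular random trees}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem{BW} N. Bergeron and D. Wise, \emph{A boundary criterion for cubulation}, Amer. J. Math. 134 (2012).

\bibitem{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992); addendum, ibid. 43 (1996).

\bibitem{Bow} L. Bowen, \emph{Periodicity and circle packings of the hyperbolic plane}, Geom. Dedicata 102 (2003).

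\bibitem{DKM} F. Dahmani, S. Krishna M S and J. P. Mutanguha, \emph{Hyperbolic hyperbolic-by-cyclic groups are cubulable}, Geom. Topol. 29 (2025).

\bibitem{DP} T. Delzant and P. Py, \emph{Cubulable K\"ahler groups}, Geom. Topol. 23 (2019).

\bibitem{Duf} G. Dufour, \emph{Cubulations de vari\'et\'es hyperboliques compactes}, thesis, Universit\'e Paris-Sud, 2012.

\bibitem{EL} G. Elek and G. Lippner, \emph{Sofic equivalence relations}, J. Funct. Anal. 258 (2010).

\bibitem{FM} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem{Forni} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem{FS} D. Friedan and S. Shenker, \emph{The analytic geometry of two-dimensional conformal field theory}, Nuclear Phys. B 281 (1987).

\bibitem{Gomes} J. F. Gomes, \emph{The triviality of representations of the Virasoro algebra with vanishing central element and $L_0$ positive}, Phys. Lett. B 171 (1986).

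\bibitem{HW} M. Hagen and D. Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the general case}, Geom. Funct. Anal. 25 (2015).

\bibitem{Ham} U. Hamenst\"adt, \emph{Word hyperbolic extensions of surface groups}, preprint, 2005.

\bibitem{Jol} P. Jolissaint, \emph{On property (T) for pairs of topological groups}, Enseign. Math. 51 (2005).

\bibitem{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem{KVW} R. Kropholler, S. Vidussi and G. Walsh, \emph{Virtual algebraic fibrations of surface-by-surface groups and orbits of the mapping class group}, arXiv:2103.06930.

\bibitem{MR} J. Manning and L. Ruffoni, \emph{Incubulable hyperbolic 3-pseudomanifold groups}, arXiv:2601.02655.

\bibitem{MT} V. Markovi\'c and O. To\v si\'c, \emph{The second variation of the Hodge norm and higher Prym representations}, J. Topol. 17 (2024).

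\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics, Cambridge Univ. Press, 1989.

\bibitem{Mir} M. Mirzakhani, \emph{Growth of Weil-Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem{MP} M. Mirzakhani and B. Petri, \emph{Lengths of closed geodesics on random surfaces of large genus}, Comment. Math. Helv. 94 (2019).

\bibitem{Mj} M. Mj, \emph{Cubulating surface-by-free groups}, with an appendix by J. Manning, M. Mj and M. Sageev, arXiv:1908.03545.

\bibitem{MoT} L. Monk and J. Thomas, \emph{The tangle-free hypothesis on random hyperbolic surfaces}, Int. Math. Res. Not. (2022), arXiv:2008.09363.

\bibitem{NR} G. Niblo and M. Roller, \emph{Groups acting on cubes and Kazhdan's property (T)}, Proc. Amer. Math. Soc. 126 (1998).

\bibitem{OAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, 2026, github.com/openai/math.

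\bibitem{Tol} D. Toledo, \emph{Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space}, Geom. Funct. Anal. 22 (2012).

\bibitem{Tro} A. Tromba, \emph{Teichm\"uller theory in Riemannian geometry}, Birkh\"auser, 1992.

\bibitem{Wise} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\bibitem{Zuk} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

\end{thebibliography}

\end{document}
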